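\documentclass[a4paper,12pt]{article}

\usepackage[english]{babel}
\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem*{thmone}{Theorem 1}
\newtheorem*{thmtwo}{Theorem 2}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\arcosh}{arcosh}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Simple closed geodesics on punctured tori\\ and the area conjecture of McShane and Rivin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\it Abstract}.
We prove the conjecture of McShane and Rivin (1995) that among all hyperbolic once-punctured tori the modular torus has the unit ball of the length norm of least area, and we show that it is the only minimizer.
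As a consequence, the modular torus and the surface of the regular ideal tetrahedron have asymptotically fewer simple closed geodesics than any other complete hyperbolic surface of finite area and of the same topological type.

\section{Introduction}

A hyperbolic once-punctured torus is called modular if it is the quotient of the Lobachevsky plane by the commutator subgroup of $PSL(2,\mathbb Z)$.
In 1955 H.~Cohn connected this group with the Markov equation, and later he described Markov triples by geodesics on the modular torus \cite{Cohn55}, \cite{Cohn71}.
In 1982 D.~Zagier \cite{Zag} proved that the number of Markov triples with entries at most $x$ is asymptotic to $C\ln^2(3x)$, where
\begin{equation}\label{C}
C=0.180717\ldots
\end{equation}

In 1995 G.~McShane and I.~Rivin \cite{MR1}, \cite{MR2} showed that on every hyperbolic once-punctured torus $X$ the lengths of simple closed geodesics define a norm on $H_1(X,\mathbb R)$.
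If $A(X)$ is the area of the unit ball of this norm, then the number of unoriented simple closed geodesics of length at most $L$ equals
\begin{equation}\label{count}
N_X(L)=\frac{3}{\pi^2}A(X)L^2+O(L\ln L).
\end{equation}
They also showed that $A(X)$ tends to infinity when $X$ degenerates, and they conjectured that {\it $A(X)$ takes its least value at the modular torus} \cite[Section 3]{MR2}.
The conjecture is recalled in the survey of H.~Parlier \cite[Section 3.2]{Par}.

In 2008 M.~Mirzakhani \cite{Mir} obtained the asymptotics of the number of simple closed geodesics on all hyperbolic surfaces of finite area.
The leading coefficient depends on the metric through a function that now bears her name; for the punctured torus this function is $A(X)$ up to a constant factor.
F.~Arana-Herrera and J.~Athreya \cite{AA} estimated the Mirzakhani function in the thin part of moduli space.
The boundary of the unit ball was studied by A.~Sorrentino and A.~Veselov \cite{SV} and by J.~Gaster \cite{Gas}.
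In 2026 N.~M.~Doan, X.~Li and V.~Nguyen \cite{DLN} expressed the area of the dual ball as a series over simple closed geodesics, and M.~Risager \cite{Ris} improved the error term in Zagier's theorem.
These works do not locate the minimum of $A(X)$. To our knowledge, it has not even been shown that the modular torus is a local minimum.

In 2019 A.~Borisenko and D.~Sukhorebska \cite{BS} classified simple closed geodesics on regular tetrahedra in Lobachevsky space.
They take the development of type $(p,q)$ from the Euclidean case, keep the order of its pieces fixed, and vary the parameter that defines the metric.
An estimate independent of $(p,q)$ shows that no geodesic degenerates during this deformation. The counting problem then becomes a problem on coprime pairs.

In this paper we approach the conjecture of McShane and Rivin by varying a parameter that takes complex values.
On Euclidean tori of unit area the unit ball always has area $\pi$.
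On hyperbolic tori the area is not constant, but near the minimum it changes very little: numerically, its value at the square torus is only about $0.3\%$ larger than at the modular torus.
We prove the following statements.

\begin{thmone}
Every hyperbolic once-punctured torus $X$ satisfies
$$A(X)\ge \frac{\pi^2C}{2}=0.8918\ldots,$$
and equality holds if and only if $X$ is the modular torus.
\end{thmone}

\begin{thmtwo}
Let $X$ be a once-punctured torus and $Y$ a four-punctured sphere, both with complete hyperbolic metrics of finite area. Then
$$\lim_{L\to\infty}\frac{N_X(L)}{L^2}\ge\frac{3C}{2},\qquad \lim_{L\to\infty}\frac{N_Y(L)}{L^2}\ge\frac{3C}{8}.$$
Equality holds exactly for the modular torus and for the surface of the regular ideal tetrahedron in Lobachevsky space, respectively.
\end{thmtwo}

Our estimate independent of $(p,q)$ says that, for twist parameters in an explicit complex strip, the complex lengths of all simple closed geodesics lie in the sector $|\arg z|<\pi/4$ (Lemma \ref{sector}).
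Hence the area continues to a periodic holomorphic function with positive real part.
By the Schwarz lemma, if the area has a critical point along a twist line away from the half twist, then its value there cannot be much smaller than its value at a rectangular torus.
In this way the two-dimensional problem is reduced to a lower bound for one explicit family of tori.
Apart from the constant (\ref{C}), the only numerical input is a short list of values of elementary functions, which are given in the text.

Several tools come from earlier work.
The strip occurs in the study of quasi-Fuchsian groups by J.~Parker and J.~Parkkonen \cite{PP}.
The telescoping argument in Lemma \ref{sector} follows the pattern of the inequalities of P.~Deift and B.~Simon \cite{DS} for Schr\"odinger operators.
The triangles of Section \ref{rect} correspond to the terms of Zagier's series for $C$.
Minimizing first along the twist is also the first step in the theorems of R.~Rankin \cite{Ran} and H.~Montgomery \cite{Mon} on the hexagonal lattice.

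\section{Definitions}

By a {\it torus} we mean a once-punctured torus with a complete metric of curvature $-1$ and of finite area, considered up to isometry.
Closed geodesics are unoriented.
The area in $H_1(X,\mathbb R)$ is normalized so that the lattice $H_1(X,\mathbb Z)$ has covolume $1$.

\begin{lemma}\label{norm}\textnormal{\cite{MR1}}.
Simple closed geodesics on a torus $X$ correspond bijectively to pairs $\pm w$ of primitive vectors of $H_1(X,\mathbb Z)$.
There is a norm $\ell$ on $H_1(X,\mathbb R)$ whose value at a primitive vector is the length of the corresponding geodesic, and \textnormal{(\ref{count})} holds with $A(X)=\textnormal{Area}\{\ell\le1\}$.
\end{lemma}

It is convenient to work with half-lengths. We put
$$\lambda=\frac{\ell}{2},\qquad S(X)=\textnormal{Area}\{\lambda\le1\}=4A(X).$$
Let $w_0,w_1,\dots,w_N=-w_0$ be primitive vectors that make a half-turn in counterclockwise order.
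The points $\pm w_j/\lambda(w_j)$ are the vertices of a polygon inscribed in the convex set $\{\lambda\le1\}$. Its area is
\begin{equation}\label{polygon}
\sum_{j=0}^{N-1}\frac{\det(w_j,w_{j+1})}{\lambda(w_j)\lambda(w_{j+1})}.
\end{equation}

We use the classical Fricke parametrization (see \cite{Gol}).
A torus with a pair of generators $U,V$ of its fundamental group is determined by the traces $(x,y,z)$ of $U,V,UV$.
The triples that occur are the solutions of $x^2+y^2+z^2=xyz$ with $x,y,z>2$, and the {\it modular torus} corresponds to $(3,3,3)$.
All these solutions are realized by the matrices $U=D(l)$ and $V=D(t)H$, where $l>0$, $t\in\mathbb R$ and
$$
D(t)=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad
H=\frac1{\sinh l}\begin{pmatrix}\cosh l&1\\1&\cosh l\end{pmatrix}.
$$
Denote this torus by $X(l,t)$ and put $S(l,t)=S(X(l,t))$. We call $t$ the {\it twist}.
The homology classes $u,v$ of $U,V$ satisfy
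\begin{equation}\label{lengths}
\lambda(u)=l,\qquad \cosh\lambda(nu+v)=\coth l\,\cosh(t+nl),\quad n\in\mathbb Z.
\end{equation}
Any basis of $H_1(X,\mathbb Z)$ can be taken as $(u,v)$.
Replacing $V$ by $UV$, or $U$ by $U^{-1}$, we see that $X(l,t+l)$ and $X(l,-t)$ are isometric to $X(l,t)$. Hence
\begin{equation}\label{sym}
S(l,t+l)=S(l,-t)=S(l,t).
\end{equation}
The function $S(l,t)$ is continuous, because $\lambda(w)$ is continuous in $(l,t)$ for each lattice vector $w$, and norms that converge on the lattice converge locally uniformly.

The geodesic in the class $pu+qv$ is said to have {\it type} $(p,q)$.
Its word in the generators is read off from a Euclidean straight line and does not depend on the metric.

\begin{lemma}\label{word}\textnormal{\cite{OZ}, \cite{MR1}}.
For coprime $p,q$ with $q\ge1$ there are integers $n_1,\dots,n_q$ such that the geodesic of type $(p,q)$ is represented by
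$W=U^{n_q}V\cdots U^{n_2}V\,U^{n_1}V$.
\end{lemma}

\begin{lemma}\label{markov}\textnormal{\cite{Cohn71}, \cite{Zag}; see also \cite[Section 2]{Ris}}.
Simple closed geodesics on the modular torus, up to its isometries, correspond bijectively to the solutions of $m_1^2+m_2^2+m_3^2=3m_1m_2m_3$ in integers $1\le m_1\le m_2\le m_3$.
Every solution other than $(1,1,1)$ and $(1,1,2)$ gives six geodesics of length $2\arcosh(3m_3/2)$.
The number of solutions with $m_3\le x$ is asymptotic to $C\ln^2(3x)$, with $C$ as in \textnormal{(\ref{C})}.
\end{lemma}

Thus $N_X(L)\sim6C(L/2)^2$ on the modular torus. Comparison with (\ref{count}) shows that the value of $S$ at this torus is
\begin{equation}\label{S0}
S_0=2\pi^2C<3.5673.
\end{equation}

Throughout the paper we use the following functions of $l$:
\begin{equation}\label{param}
\sigma=\ln\sinh l,\qquad \alpha=\arccos(\tanh l)=\arctan e^{-\sigma},\qquad \eta=\frac{2\pi\alpha}{l},\qquad R=\sinh\eta.
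\end{equation}
When $l$ increases, $\sigma$ increases and $\alpha,\eta,R$ decrease.

\section{Properties of simple closed geodesics under a complex twist}

In this section $l$ is fixed and $\Pi$ denotes the strip $|\im t|<\alpha$.

\begin{lemma}\label{elem}
If $m\in\mathbb C$ and $\re m>1$, then
$$\frac{1-\re(1/m)}{\re m-1}\ge\frac{e^{2|\arg m|}}{|m|^2}.$$
\end{lemma}

\begin{proof}
Put $r=|m|$ and $\psi=|\arg m|<\pi/2$. After clearing denominators the inequality becomes
$$r^2+e^{2\psi}\ge r(1+e^{2\psi})\cos\psi=2re^{\psi}\cosh\psi\cos\psi .$$
We have $r^2+e^{2\psi}\ge2re^\psi$. Also $\cosh\psi\cos\psi\le1$, since the logarithmic derivative of this product is $\tanh\psi-\tan\psi\le0$.
\end{proof}

\begin{lemma}\label{sector}
For every type $(p,q)$ the half-length $\lambda(pu+qv)$, as a function of $t$, extends to a holomorphic function $\Lambda$ on $\Pi$ such that
$$|\im\Lambda|<\re\Lambda .$$
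\end{lemma}

\begin{proof}
For $q=0$ the function is the constant $l$. So we may assume that $q\ge1$ and take the word $W$ from Lemma \ref{word}.
Let $t=r+i\varphi\in\Pi$ and put
$$
r_j=r+n_jl,\qquad M=D\Big(\frac{i\varphi}2\Big)HD\Big(\frac{i\varphi}2\Big)=\begin{pmatrix}a&b\\ b&\bar a\end{pmatrix},\qquad a=e^{i\varphi}\coth l,\quad b=\frac1{\sinh l}.
$$
The matrix $W$ is conjugate, by $D(i\varphi/2)$, to
$$\widetilde W=D(r_q)M\cdots D(r_1)M.$$
We have $|a|^2-b^2=1$, and the condition $|\varphi|<\alpha$ gives $\re a>1$.

Let the matrices act by fractional linear maps. If $\re z\ge0$ and $m=bz+\bar a$, then $\re m>1$ and $M(z)=(a-1/m)/b$.
Therefore $M$ sends the closed right half-plane, with the point $\infty$ included, into the open right half-plane.
The map $D(r_j)$ is multiplication by $e^{2r_j}>0$.
By Brouwer's theorem $\widetilde W$ has a fixed point $z_1$ with $\re z_1>0$. Define
$$z_{j+1}=e^{2r_j}M(z_j),\qquad m_j=bz_j+\bar a,\qquad \Lambda=\sum_{j=1}^q(\ln m_j-r_j),$$
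with the principal value of the logarithm.
Then $z_{q+1}=z_1$, and $D(r_j)M$ sends the vector $(z_j,1)$ to $e^{-r_j}m_j(z_{j+1},1)$.
So $(z_1,1)$ is an eigenvector of $\widetilde W$ with eigenvalue $e^{\Lambda}$.

From $\re a>1$ and Lemma \ref{elem} we get
$$
\frac{\re z_{j+1}}{\re z_j}=e^{2r_j}\,\frac{\re a-\re(1/m_j)}{\re m_j-\re a}
>e^{2r_j}\,\frac{1-\re(1/m_j)}{\re m_j-1}\ge\frac{e^{2r_j+2|\arg m_j|}}{|m_j|^2}.
$$
The product of the left sides over $j=1,\dots,q$ equals $1$. Taking logarithms, we obtain
$$\re\Lambda>\sum_{j=1}^q|\arg m_j|\ge|\im\Lambda|.$$

In particular $|e^\Lambda|>1$, so $e^\Lambda$ is the simple eigenvalue of larger modulus.
It follows that $z_1$ is unique and that $z_1,\dots,z_q$ and $\Lambda$ depend continuously on $t$.
Since $2\cosh\Lambda=\tr W$ is holomorphic in $t$ and $\sinh\Lambda\ne0$, the function $\Lambda$ is holomorphic.
For real $t$ the entries of $\widetilde W$ are positive. Then all $z_j$ are positive and $\Lambda=\arcosh(\tr W/2)=\lambda(pu+qv)$.
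\end{proof}

\begin{cor}\label{positive}
The function $t\mapsto S(l,t)$ extends to a holomorphic function on $\Pi$ with positive real part.
\end{cor}

\begin{proof}
Let $F_n(t)$ be the sum (\ref{polygon}) formed with all primitive vectors $pu+qv$ such that $|p|\le n$, $0\le q\le n$.
By Lemma \ref{sector} every term is holomorphic on $\Pi$ and has positive real part.
Hence the functions $(F_n-1)/(F_n+1)$ are bounded by $1$.
For real $t$ we have $F_n(t)\to S(l,t)$, since rational directions are dense.
By Vitali's theorem $(F_n-1)/(F_n+1)$ converges on $\Pi$ to a holomorphic function $g$ with $|g|\le1$.
On the real axis $|g|<1$, so $|g|<1$ everywhere. The function $(1+g)/(1-g)$ is the required extension.
\end{proof}

\begin{lemma}\label{schwarz}
Suppose $R>1$ and $0\le t_0\le l/2$. Put
\begin{equation}\label{K}
K=\max\Big\{1,\;1-\cos\frac{2\pi t_0}{l}\Big\}\le2 .
\end{equation}
Then
\begin{equation}\label{first}
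\frac{|S(l,0)-S(l,t_0)|}{S(l,0)+S(l,t_0)}\le\frac KR .
\end{equation}
If, in addition, $t_0<l/2$ and $\frac{\partial S}{\partial t}(l,t_0)=0$, then
\begin{equation}\label{second}
\frac{|S(l,0)-S(l,t_0)|}{S(l,0)+S(l,t_0)}\le\frac{K^2}{R^2}.
\end{equation}
\end{lemma}

\begin{proof}
For $t_0=0$ there is nothing to prove, so let $t_0>0$.
By (\ref{sym}) the extension from Corollary \ref{positive} is even and has period $l$.
Therefore it equals $f(\cos(2\pi t/l))$, where $f$ is holomorphic on the image of $\Pi$ under $t\mapsto\cos(2\pi t/l)$ and $\re f>0$.
This image is the interior of the ellipse with semi-axes $\cosh\eta$ and $\sinh\eta$, and it contains the disc $|\zeta|<R$.

Let $\zeta_0=\cos(2\pi t_0/l)$. Since $f(\zeta_0)>0$, the function
$$g(\zeta)=\frac{f(\zeta)-f(\zeta_0)}{f(\zeta)+f(\zeta_0)}$$
is bounded by $1$ in the disc, and $g(\zeta_0)=0$. The Schwarz lemma gives
$$|g(1)|\le\rho,\qquad\text{where}\quad \rho=\frac{R(1-\zeta_0)}{R^2-\zeta_0}.$$
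Under the additional assumptions $\sin(2\pi t_0/l)\ne0$, so $f'(\zeta_0)=0$.
Then $g$ vanishes at $\zeta_0$ to order at least two, and $|g(1)|\le\rho^2$.
Finally, $\rho\le(1-\zeta_0)/R$ if $\zeta_0\le0$, and $\rho\le1/R$ if $\zeta_0\ge0$.
\end{proof}

\section{Properties of the unit ball of a rectangular torus}\label{rect}

We call $X(l,0)$ a {\it rectangular torus}. In this section all quantities are functions of $\sigma$, and a prime denotes the derivative with respect to $\sigma$.
Put $s=\sinh l=e^\sigma$ and
$$l_n=\lambda(nu+v)=\arcosh(\coth l\,\cosh nl),\qquad h=l_0 .$$
Then $\sinh h=e^{-\sigma}$ and $\cosh l_1=\cosh l\cosh h=2\cosh\sigma$.
So the interchange of $u$ and $v$ replaces $\sigma$ by $-\sigma$.
Since $\tr UV=\tr U^{-1}V$, the unit ball is symmetric with respect to both coordinate axes.

Consider the inscribed polygon that is symmetric in both axes and whose vertices in the first quadrant have directions
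$(1,0)$, $(3,1)$, $(2,1)$, $(1,1)$, $(1,2)$, $(1,3)$, $(0,1)$.
It consists of an octagon and sixteen triangles. From (\ref{polygon}) we obtain
\begin{equation}\label{24}
S(l,0)\ge P(\sigma)+2\sum_{n=1}^2\big(T_n(\sigma)+T_n(-\sigma)\big),
\end{equation}
where
$$P=\frac{2(l+h)}{l\,h\,l_1},\qquad T_n=\frac{l+l_n-l_{n+1}}{l\,l_n\,l_{n+1}}.$$
At $\sigma=0$ the half-lengths are
\begin{equation}\label{square}
\begin{aligned}
l=h&=\arsinh1=0.8813735\ldots, & l_1&=\arcosh2=1.3169578\ldots,\\
l_2&=\arcosh3\sqrt2=2.1241455\ldots, & l_3&=\arcosh10=2.9932228\ldots
\end{aligned}
\end{equation}

\begin{lemma}\label{octagon}
We have $P(\sigma)>3.4461$ for all $\sigma$, and $P(\sigma)>3.579$ for $|\sigma|\ge1.07$.
\end{lemma}

\begin{proof}
Put $y=2\cosh\sigma-2\ge0$, $k=\arsinh1$ and $d=\arcosh2$. Then
$$\cosh l_1=2+y,\qquad \cosh(l+h)=3+y,\qquad \cosh(l-h)=1+y .$$
Using $4lh=(l+h)^2-(l-h)^2$ and $\int_0^\infty(z+\cosh r)^{-1}dr=\arcosh z/\sqrt{z^2-1}$, we get
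$$
lh=\frac12\int_{1+y}^{3+y}\frac{\arcosh z}{\sqrt{z^2-1}}\,dz=\frac12\int_{-1}^1\int_0^\infty\frac{dr\,dw}{2+y+(w+\cosh r)} .
$$
Since $w+\cosh r\ge0$, the product $(1+y/2)\,lh$ is a concave function of $y$.
At $y=0$ it equals $k^2$, and its logarithmic derivative is
$\frac12-(1-k/\sqrt2)/(2k^2)=0.2574\ldots$ Hence
\begin{equation}\label{o1}
(1+y/2)\,lh\le k^2(1+0.258y).
\end{equation}
The function $\arcosh$ is concave and $1/(\sqrt3\,d)=0.4383\ldots$, so
\begin{equation}\label{o2}
l_1\le d(1+0.439y).
\end{equation}
By concavity we also have $\sqrt{(z+y)^2-1}\le\sqrt{z^2-1}\,\big(1+\frac{z}{z^2-1}y\big)$.
The measure $dz/\sqrt{z^2-1}$ on $[2,3]$ has mass $2k-d$, and the mean of $z/(z^2-1)$ with respect to it is $(3^{-1/2}-8^{-1/2})/(2k-d)=0.5020\ldots$
Jensen's inequality gives
\begin{equation}\label{o3}
l+h-l_1=\int_2^3\frac{dz}{\sqrt{(z+y)^2-1}}\ge\frac{2k-d}{1+0.503y}.
\end{equation}

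Let $\delta=(2k-d)/d=0.33849\ldots$ Note that $(1+0.439y)(1+0.503y)\le(1+y/2)(1+0.45y)$.
From (\ref{o1})--(\ref{o3}) we obtain
\begin{align*}
P&\ge\frac{2}{k^2(1+0.258y)}\Big(1+\frac y2+\frac{\delta}{1+0.45y}\Big)\\
&=\frac{2}{k^2(1+0.258y)}\Big(1+\delta+(0.5-0.45\delta)y+\frac{0.2025\,\delta y^2}{1+0.45y}\Big).
\end{align*}
Here $0.5-0.45\delta>0.347>0.258(1+\delta)$ and $2(1+\delta)/k^2=4/(kd)=3.446101\ldots$ Therefore
$$P>3.4461+\frac{0.176\,y^2}{(1+0.45y)(1+0.258y)}.$$
The last fraction increases with $y$ and exceeds $0.133$ at $y=1.25$. If $|\sigma|\ge1.07$, then $y>1.25$.
\end{proof}

\begin{lemma}\label{defect}
Let $n=1$ or $n=2$, and let $x_n=\cosh l\,\sinh nl$. Then $T_n\ge e^{-G_n}$, where
\begin{equation}\label{G}
G_n=\arsinh x_n+\ln\coth l+\frac12\ln\Big(\cosh^2(n+1)l+\frac14\Big)+\ln l+\ln l_n+\ln l_{n+1}.
\end{equation}
\end{lemma}

\begin{proof}
The definition of $l_n$ gives
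$$\sinh l\,\sinh l_n=\sqrt{1+x_n^2},\qquad \cosh l_{n\pm1}=\cosh l\,\cosh l_n\pm x_n .$$
Put $z=\cosh l_{n+1}$ and $\varepsilon=\sqrt{1+x_n^2}-x_n=e^{-\arsinh x_n}$.
Then $\cosh(l+l_n)=z+\varepsilon$. Since $(w^2-1)^{-1/2}$ is convex,
$$l+l_n-l_{n+1}=\int_z^{z+\varepsilon}\frac{dw}{\sqrt{w^2-1}}\ge\frac{\varepsilon}{\sqrt{(z+\varepsilon/2)^2-1}} .$$
From $\varepsilon^2+2x_n\varepsilon=1$ and $z-2x_n=\cosh l_{n-1}$ we get
$$(z+\varepsilon/2)^2-1=z^2+\varepsilon\cosh l_{n-1}-\tfrac34\varepsilon^2 .$$
As $z=\coth l\,\cosh(n+1)l$, it remains to check that
\begin{equation}\label{quarter}
\varepsilon\cosh l_{n-1}-\tfrac34\varepsilon^2\le\tfrac14\coth^2l .
\end{equation}

For $n=1$ inequality (\ref{quarter}) says that $(\coth l-\varepsilon)(\coth l-3\varepsilon)\ge0$.
This is true because $\sqrt{1+x_1^2}\ge\cosh l$, and hence
$$\frac{\coth l}{\varepsilon}\ge\coth l\,(x_1+\cosh l)=\cosh^2l+s+\frac1s\ge3 .$$
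For $n=2$ we have $\varepsilon\le1/(2x_2)=1/(4s\cosh^2l)$ and $\cosh l_1=\cosh^2l/s$.
So the left side of (\ref{quarter}) is at most $1/(4s^2)\le\frac14\coth^2l$.
\end{proof}

\begin{lemma}\label{triangles}
For all $\sigma$,
\begin{align*}
2\big(T_1(\sigma)+T_1(-\sigma)\big)&\ge0.11988\,e^{-2.21\sigma^2}\cosh(3.228\,\sigma),\\
2\big(T_2(\sigma)+T_2(-\sigma)\big)&\ge0.00876\,e^{-2.825\sigma^2}\cosh(5.273\,\sigma).
\end{align*}
\end{lemma}

\begin{proof}
For each summand $g$ of (\ref{G}) we find a number $b$ such that
\begin{equation}\label{parabola}
g(\sigma)\le g(0)+g'(0)\sigma+\frac b2\sigma^2\qquad\text{for all }\sigma .
\end{equation}
We have $l'=\tanh l$, and $0\le(\ln(1+\kappa s^2))''\le1$ for every constant $\kappa>0$.
Moreover,
$$\cosh^2l=1+s^2,\quad \cosh2l=1+2s^2,\quad \cosh3l=(1+4s^2)\cosh l,$$
and $x_1=s\cosh l$, $x_2=2s\cosh^2l$. Hence for $m=1,2,3$ and $n=1,2$
\begin{equation}\label{basic}
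\begin{aligned}
0\le(\ln\cosh ml)''&\le\frac m2, &\qquad (\ln\coth l)''&\le\frac12,\\
0\le(\ln x_n)''&\le\frac n2, & (\ln\cosh l_m)''&\le\frac{m+1}2 .
\end{aligned}
\end{equation}

1. Let $\tau=\tanh^2l\in(0,1)$. Then $(\ln x_n)'=1+n\tau$ and
$$
(\arsinh x_n)''=\frac{x_n(1+n\tau)^2}{(1+x_n^2)^{3/2}}+\frac{x_n(\ln x_n)''}{(1+x_n^2)^{1/2}}\le\frac{(1+n\tau)^2}{2\sqrt{1+x_n^2}}+\frac n2 .
$$
For $n=1$ we use $(1-\tau)^2(1+x_1^2)=1-\tau+\tau^2\ge\frac34$ and $(1+\tau)^2(1-\tau)\le\frac{32}{27}$.
The right side is then at most $\frac{32}{27\sqrt3}+\frac12<1.19$.
For $n=2$ we use $1+x_2^2\ge\cosh^4l=(1-\tau)^{-2}$ and $(1+2\tau)^2(1-\tau)\le2$.
The right side is then at most $2$.

2. Let $f=\ln\cosh ml$. Differentiating twice, we get
$$\Big(\frac12\ln\Big(e^{2f}+\frac14\Big)\Big)''\le f''+\frac12\Big(\frac{f'}{\cosh ml}\Big)^2 .$$
For $m=2$ we have $f'/\cosh2l=4s^2/(1+2s^2)^2\le\frac12$, which gives $b=1.125$.
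For $m=3$ we have $0\le f'/\cosh3l\le3l/\cosh3l\le1/\sqrt2$, which gives $b=1.75$.

3. The derivative $(\ln l)'=\tanh l/l$ decreases, so for $\ln l$ we take $b=0$.

4. The quantity $\ln l_m$ is an increasing concave function of $\ln\cosh l_m$, with derivative $1/(l_m\tanh l_m)$.
We bound this function by its tangent line at the point corresponding to $\sigma=0$ and apply (\ref{basic}).
This gives (\ref{parabola}) with $b$ equal to the value of $(m+1)/(2l_m\tanh l_m)$ at $\sigma=0$.

Using (\ref{square}), we obtain the following table. The values of $g'(0)$ are rounded down and the values of $b$ are rounded up.
$$
\renewcommand{\arraystretch}{1.2}
\begin{array}{l|rl|rl}
 &\multicolumn{2}{c|}{n=1}&\multicolumn{2}{c}{n=2}\\
g& g'(0)& b& g'(0)& b\\ \hline
\arsinh x_n&1.224744&1.19&1.940285&2\\
\ln\coth l&-0.500000&0.5&-0.500000&0.5\\
\frac12\ln\big(\cosh^2(n+1)l+\frac14\big)&1.297297&1.125&2.089552&1.75\\
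\ln l&0.802278&0&0.802278&0\\
\ln l_n&0.000000&0.877&0.403688&0.727\\
\ln l_{n+1}&0.403688&0.727&0.537233&0.672\\ \hline
G_n&3.228007&4.42&5.273036&5.65
\end{array}
$$
Adding the inequalities $T_n\ge e^{-G_n}$ at $\sigma$ and $-\sigma$, we find
$$2\big(T_n(\sigma)+T_n(-\sigma)\big)\ge4e^{-G_n(0)}e^{-b\sigma^2/2}\cosh\big(G_n'(0)\sigma\big),$$
with $b$ from the last row. Finally, with the values (\ref{square}),
$$
4e^{-G_1(0)}=\frac{4(\sqrt3-\sqrt2)}{\sqrt{18.5}\;l\,l_1l_2}=0.119884\ldots,\qquad
4e^{-G_2(0)}=\frac{4(\sqrt{17}-4)}{\sqrt{100.5}\;l\,l_2l_3}=0.008765\ldots
$$
This proves the lemma.
\end{proof}

\begin{cor}\label{rectbound}
Every rectangular torus satisfies $S(l,0)>3.5747$. If $|\sigma|\le0.3$, then
\begin{equation}\label{quadratic}
S(l,0)>3.5747+0.4\,\sigma^2 .
\end{equation}
\end{cor}

\begin{proof}
Let $w=\sigma^2\le0.09$. From $e^{-r}\ge1-r+r^2/2-r^3/6$ and $\cosh r\ge1+r^2/2+r^4/24$ we get
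\begin{align*}
e^{-2.21w}\cosh(3.228\,\sigma)&\ge(1-2.21w+2.28w^2)(1+5.209w+4.52w^2)\\
&\ge1+2.999w-4.72w^2\ge1+2.574w,\\
e^{-2.825w}\cosh(5.273\,\sigma)&\ge(1-2.825w+3.65w^2)(1+13.9w+32.2w^2)\\
&\ge1+11.075w-3.42w^2-40.3w^3\ge1+10.44w .
\end{align*}
We have $3.4461+0.11988+0.00876>3.5747$ and $0.11988\cdot2.574+0.00876\cdot10.44>0.4$.
So (\ref{quadratic}) follows from (\ref{24}) and Lemmas \ref{octagon} and \ref{triangles}.

The concave functions $3.228r-2.21r^2$ and $5.273r-2.825r^2$ exceed $0.76>\ln2$ at $r=0.3$ and at $r=1.07$, and hence between these points.
Since $\cosh r\ge e^{|r|}/2$, for $0.3\le|\sigma|\le1.07$ the right sides in Lemma \ref{triangles} are at least $0.11988$ and $0.00876$.
Again $S(l,0)>3.5747$.
For $|\sigma|\ge1.07$ it suffices to use $S(l,0)\ge P(\sigma)$ and Lemma \ref{octagon}.
\end{proof}

\section{Necessary conditions for the minimality of the area}

\begin{lemma}\label{thick}
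If $S(l,t)\le S_0$, then $\cosh l>1.3$.
\end{lemma}

\begin{proof}
Suppose $\cosh l\le1.3$. Then $\sigma\le\frac12\ln0.69<-0.185$, $\eta>7.289$ and $R>730$.
By (\ref{sym}) we may assume that $0\le t\le l/2$. Inequality (\ref{first}) gives
$$S(l,t)\ge S(l,0)\,\frac{1-2/R}{1+2/R}\ge S(l,0)\Big(1-\frac4R\Big).$$
If $\sigma\ge-0.3$, then $S(l,0)>3.588$ by (\ref{quadratic}), and $S(l,t)>3.588\,(1-4/730)>3.568$.
If $\sigma<-0.3$, then $\eta>8.54$ and $R>2500$, so $S(l,t)>3.5747\,(1-4/2500)>3.568$.
In both cases $S(l,t)>S_0$ by (\ref{S0}).
\end{proof}

For $|\sigma|\le0.3$ define
$$E(\sigma)=(0.0074+0.4\,\sigma^2)R^2 .$$
At $\sigma=0.3$ we have $l=1.1084\ldots$ and $\eta=3.614\ldots$ Hence $\eta>3.61$ and $R>18.5$ on the whole interval.

\begin{lemma}\label{critical}
Suppose that $|\sigma|\le0.3$, $0\le t_0<l/2$, $S(l,t_0)\le S_0$ and $\frac{\partial S}{\partial t}(l,t_0)=0$.
Then
$$E(\sigma)<7.22\,K^2,$$
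where $K$ is defined by \textnormal{(\ref{K})}.
\end{lemma}

\begin{proof}
From (\ref{second}), (\ref{S0}) and $K/R<2/18.5$ we obtain
$$
S(l,0)\le S(l,t_0)\Big(1+\frac{2K^2/R^2}{1-K^2/R^2}\Big)<3.5673+7.22\,\frac{K^2}{R^2}.
$$
Comparing this with (\ref{quadratic}), we get the required inequality.
\end{proof}

\begin{lemma}\label{monotone}
The function $E(\sigma)$ decreases on $[-0.3,\,0.3]$.
\end{lemma}

\begin{proof}
For $\sigma\le0$ both factors decrease. Let $0\le\sigma\le0.3$. Then $\alpha\le\pi/4$, $l<1.11$, and (\ref{param}) gives
$$
-\frac{d\ln R}{d\sigma}\ge-\frac{d\eta}{d\sigma}=\eta\Big(\frac1{2\alpha\cosh\sigma}+\frac{\tanh l}{l}\Big)>3.6\,(0.6+0.7)>4 .
$$
The logarithmic derivative of $0.0074+0.4\sigma^2$ is at most $\sqrt{0.4/0.0074}<8$. Hence $d\ln E/d\sigma<0$.
\end{proof}

\section{Proof of Theorem 1}

1. Take any torus, and let $u$ be the class of its shortest simple closed geodesic.
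The torus has the form $X(l,t)$ with $0\le t\le l/2$. By (\ref{lengths}),
$$\cosh l\le\cosh\lambda(v)\le\coth l\,\cosh\frac l2 .$$
So $2\sinh(l/2)\le1$, that is, $\cosh l\le3/2$.
By Lemma \ref{thick} every torus with $S\le S_0$ is represented in the compact set $1.3\le\cosh l\le1.5$, $0\le t\le l/2$.
Therefore $S$ attains its minimum over all tori.

Let $X$ be any torus at which the minimum is attained. Then $S(X)\le S_0$.
Moreover, for every choice of the basis $(u,v)$ the derivative of $S$ with respect to the twist vanishes at $X$.

2. We need five points of an auxiliary curve. For $0.3\le\xi\le0.5$ define $\hat l,\hat t>0$ by
\begin{equation}\label{hat}
\sinh^2\hat l=\frac{1+\xi^2}{2\xi},\qquad \sinh\hat t=\xi .
\end{equation}
Let $\hat\sigma,\hat\alpha,\hat R,\hat E,\hat K$ be the values of $\sigma,\alpha,R,E,K$ at $l=\hat l$, $t_0=\hat t$.
They are given in the following table, with an error of at most one unit in the last digit.
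\begin{equation}\label{table}
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|cccccc|cc}
\xi&\hat l&\hat t&\hat\sigma&\hat\alpha&\hat R&\hat K&\hat E&7.22\hat K^2\\ \hline
0.30&1.1073&0.2957&0.2985&0.6383&18.69&1.107&15.0&8.8\\
0.34&1.0667&0.3338&0.2475&0.6629&24.80&1.385&19.6&13.8\\
0.38&1.0332&0.3714&0.2047&0.6838&31.97&1.635&24.7&19.3\\
0.42&1.0053&0.4085&0.1684&0.7016&40.11&1.832&30.2&24.2\\
0.50&0.9624&0.4812&0.1116&0.7297&58.60&2.000&42.5&28.9
\end{array}
\end{equation}
When $\xi$ increases, $\hat l$ decreases and $\hat t$ increases. At $\xi=0.5$ we have $\cosh\hat l=\cosh2\hat t=3/2$.
Hence $\hat t<\hat l/2$ for $\xi<0.5$, and $\hat K$ is nondecreasing in $\xi$.
Also $0<\hat\sigma<0.3$, and by Lemma \ref{monotone} the quantity $\hat E$ increases with $\xi$.

In (\ref{table}) the value of $\hat E$ in each row is greater than the value of $7.22\hat K^2$ in the next row.
By monotonicity on each of the four intervals we obtain
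\begin{equation}\label{final}
\hat E>7.22\,\hat K^2\qquad\text{for all }\xi\in[0.3,\,0.5].
\end{equation}

3. Write $X=X(l,t)$ with $1.3<\cosh l\le1.5$ and $0\le t\le l/2$.
Then $\sigma>-0.19$, and $\sigma$ does not exceed the value of $\hat\sigma$ at $\xi=0.5$.
By Lemma \ref{monotone} and the last row of (\ref{table}),
$$E(\sigma)>42>7.22\cdot4 .$$
If $t<l/2$, this contradicts Lemma \ref{critical}. Hence $t=l/2$.

4. Put $\xi=\cosh l-1\in(0.3,\,0.5]$. From (\ref{lengths}) we get
$$\cosh\lambda(v)=\cosh\lambda(v-u)=\coth l\,\cosh\frac l2=\frac{1+\xi}{\sqrt{2\xi}} .$$
So $\lambda(v)$ is the number $\hat l$ from (\ref{hat}).
Now describe the same torus in the basis $(v,u)$. It has the form $X(\hat l,t_1)$, where by (\ref{lengths})
$$\cosh t_1=\tanh\hat l\,\cosh l=\sqrt{1+\xi^2}.$$
Thus $t_1=\pm\hat t$, and $X$ is isometric to $X(\hat l,\hat t)$.

If $\xi<0.5$, then $\hat t<\hat l/2$, and Lemma \ref{critical} gives $\hat E<7.22\hat K^2$. This contradicts (\ref{final}).
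Therefore $\xi=0.5$. The classes $u$, $v-u$ and $v$ all have trace $3$, so $X$ is the modular torus.
Together with (\ref{S0}) and $S=4A$ this gives

\begin{thmone}
Every hyperbolic once-punctured torus $X$ satisfies $A(X)\ge\pi^2C/2$, and equality holds if and only if $X$ is the modular torus.
\end{thmone}

\section{Proof of Theorem 2}

For tori the statement follows from Theorem 1 and (\ref{count}).
For spheres we use the classical correspondence between the two kinds of surfaces.

Let $\Gamma\subset\mathbb C$ be a lattice, and give $\Omega=\mathbb C\setminus\Gamma$ its complete conformal hyperbolic metric.
The maps $z\mapsto\pm z+w$, $w\in\Gamma$, are isometries of $\Omega$. Put
$$X_\Gamma=\Omega/\{z\mapsto z+w:\ w\in\Gamma\},\qquad Y_\Gamma=\Omega/\{z\mapsto\pm z+2w:\ w\in\Gamma\}.$$
Then $X_\Gamma$ is a once-punctured torus and $Y_\Gamma$ is a four-punctured sphere.
The double cover of a sphere branched at four points is an elliptic curve.
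Hence every complete hyperbolic four-punctured sphere of finite area is $Y_\Gamma$ for a lattice $\Gamma$ that is unique up to similarity.

\begin{lemma}\label{double}
For every lattice $\Gamma$ and every $L>0$ we have $N_{Y_\Gamma}(L)=N_{X_\Gamma}(L/2)$.
\end{lemma}

\begin{proof}
On both surfaces the isotopy classes of essential nonperipheral simple closed curves correspond bijectively to pairs $\pm w$ of primitive vectors of $\Gamma$.
The class of $\pm w$ contains the image of a Euclidean line that is parallel to $w$ and avoids $\Gamma$ \cite[Section 2.2]{FM}.
This line closes up on $X_\Gamma$ after translation by $w$, and on $Y_\Gamma$ after translation by $2w$.

Lift to $\Omega$ a homotopy between the image of the line on $X_\Gamma$ and the geodesic of length $\ell(w)$.
We get a geodesic in $\Omega$ that is invariant under $z\mapsto z+w$ and is equivariantly homotopic to the line.
Its arc from a point $z$ to $z+2w$ projects to a closed geodesic on $Y_\Gamma$ in the class of $\pm w$.
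A free homotopy class contains at most one closed geodesic, so the simple closed geodesic of this class on $Y_\Gamma$ has length $2\ell(w)$.
\end{proof}

From Lemma \ref{double}, formula (\ref{count}) and Theorem 1 we obtain
$$\lim_{L\to\infty}\frac{N_{Y_\Gamma}(L)}{L^2}=\frac{3A(X_\Gamma)}{4\pi^2}\ge\frac{3C}8,$$
with equality if and only if $X_\Gamma$ is the modular torus.
The modular torus has a conformal automorphism of order three, so it corresponds to the hexagonal lattice.
The surface of the regular ideal tetrahedron has a rotation of order three that fixes one puncture and permutes the others.
Conformally it is the plane $\mathbb C$ without the cube roots of unity, so it also corresponds to the hexagonal lattice.
We have proved

\begin{thmtwo}
Let $X$ be a once-punctured torus and $Y$ a four-punctured sphere, both with complete hyperbolic metrics of finite area. Then
$$\lim_{L\to\infty}\frac{N_X(L)}{L^2}\ge\frac{3C}{2},\qquad \lim_{L\to\infty}\frac{N_Y(L)}{L^2}\ge\frac{3C}{8}.$$
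Equality holds exactly for the modular torus and for the surface of the regular ideal tetrahedron in Lobachevsky space, respectively.
\end{thmtwo}

The regular ideal tetrahedron is the limit of the regular tetrahedra of \cite{BS} as the plane angles of the faces tend to zero.
The limiting coefficient given there is $27/(32\pi^2\ln^23)=0.0708\ldots$
It is derived from a lower bound for the lengths, so it should be read as an upper estimate. In this sense it agrees with the exact value $3C/8=0.0677\ldots$

\end{document}
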